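\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}
\usepackage[english]{babel}

\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}

\newenvironment{Proof}[1][Proof]{\proof[\rm\textbf{#1}]}{\endproof}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calY}{{\mathcal Y}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\mathrm{d}}

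\title{Many odd zeta values lie outside a number field of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a number field whose degree $d$ is at most a small constant times $s/\log s$. We prove that at least a constant times
$\min\{(s/\log s)^{2/3},\,(s/(d\log s))^2\}$
of the numbers $\zeta(3),\zeta(5),\ldots,\zeta(s)$ lie outside $K$, and are even $\Q$-linearly independent modulo $K$. When $d\leq s^{2/3-\eps}$, the number of values outside $K$ is at least of order $s^{2/3}$. For all degrees up to $s^{3/4-\eps}$ our bound exceeds, by a power of $s$, the bound of Fischler, Lai, Sprang and Zudilin for the number of irrational values. We also show that the products of $j$ of these zeta values span a rational vector space of dimension at least of order $(s/\log s)^{1-3^{-j}}$.

The proof rests on an interpolation determinant built from rational dilations of the digamma function.
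\end{abstract}

\section*{Introduction}

Euler's evaluation of the Riemann zeta function at the positive even integers, together with Lindemann's theorem, shows that $\zeta(2),\zeta(4),\ldots$ are transcendental. The same is expected of $\zeta(3),\zeta(5),\ldots$, so that a number field should contain none of them. Very little of this is known, and even for the field $\Q$ the available results mostly take the form of a lower bound for the number of odd zeta values that the field misses.

\bigskip

Ap\'ery \cite{Apery} proved that $\zeta(3)$ is irrational, and a proof for $\zeta(5)$ was recently posted by Fauzan \cite{Fauzan}. Ball and Rivoal \cite{BR,Rivoal} showed that the dimension of the $\Q$-span of $\zeta(3),\zeta(5),\ldots,\zeta(s)$ is at least of order $\log s$. A much larger number of irrational values was then obtained in \cite{FSZ}, through an elimination procedure that originates in work of Zudilin \cite{Zudilin} and Sprang \cite{Sprang}.

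\begin{Th}[Fischler--Sprang--Zudilin]\label{thFSZ}
For every $\eps>0$ and every odd $s\geq s_0(\eps)$, the list $\zeta(3),\zeta(5),\ldots,\zeta(s)$ contains at least $2^{(1-\eps)\log s/\log\log s}$ irrational numbers.
\end{Th}

Lai and Yu \cite{LY} raised this count to $1.19\sqrt{s/\log s}$, and Lai \cite{Lai} replaced the constant with $1.284$. The best bound in the literature is
\begin{equation}\label{eqFLSZ}
2.78\,\sqrt{\frac{s\log\log s}{\log s}},
\end{equation}
due to Fischler, Lai, Sprang and Zudilin \cite{FLSZ}. In another direction, Fischler \cite{SFSiegel} proved that $1,\zeta(3),\ldots,\zeta(s)$ span a space of dimension at least $0.21\sqrt{s/\log s}$. This produces odd zeta values outside a number field, provided that its degree is below that dimension.

\bigskip

Here we replace $\Q$ in Theorem~\ref{thFSZ} with a number field whose degree may be almost as large as~$s$. Throughout the paper $s\geq3$ is an odd integer, number fields are subfields of $\C$, and
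$$T=\frac{s}{17000\,\log s}.$$
The numerical constants have not been optimized.

\begin{Th}\label{thmain}
Let $K$ be a number field of degree $d\leq T$. Then at least
\begin{equation}\label{eqmain}
\min\Big\{T^{2/3},\ \Big(\frac Td\Big)^2\Big\}
\end{equation}
of the numbers $\zeta(3),\zeta(5),\ldots,\zeta(s)$ lie outside $K$. If moreover $d\leq s^{2/3-\eps}$ with $\eps>0$, and $s\geq s_0(\eps)$, then at least $\frac1{210}(\eps s)^{2/3}$ of them lie outside $K$.
\end{Th}

Thus, for large $s$, a field of degree at most $s^{3/4-\eps}$ misses more values than \eqref{eqFLSZ} guarantees for $\Q$, by a power of $s$. The bound of Theorem~\ref{thFSZ} remains valid for all fields of degree at most $s^{1-1/\log\log s}$. The values counted by \eqref{eqmain} can in fact be chosen independent modulo $K$, and the generator of $K$ need not be algebraic.

\begin{Th}\label{ththeta}
Let $\theta\in\C$, and let $d$ be an integer with $1\leq d\leq T$. Then at least $\min\{T^{2/3},(T/d)^2\}$ of the numbers $\zeta(3),\zeta(5),\ldots,\zeta(s)$ are $\Q$-linearly independent modulo $\Span_\Q(1,\theta,\ldots,\theta^{d-1})$.
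\end{Th}

For polynomials of bounded degree in the odd zeta values, the exponent of $s$ can be brought arbitrarily close to $1$. It is already $8/9$ in degree two.

\begin{Th}\label{thprod}
For every $j\geq1$, the products $\zeta(i_1)\cdots\zeta(i_j)$ with $i_1,\ldots,i_j\in\{3,5,\ldots,s\}$ span a $\Q$-vector space of dimension at least $T^{1-3^{-j}}$.
\end{Th}

These results fall short of what is expected. They do not give a positive proportion of irrational values, and the exponent in the count never exceeds $2/3$. Nor do they show that any individual odd zeta value has degree greater than $2$.

\bigskip

All three theorems come from one inequality, which says that multiplication by the odd zeta values enlarges every $\Q$-subspace of $\C$ of small dimension.

\begin{Th}\label{thexp}
Let $U\neq\{0\}$ and $W$ be finite-dimensional $\Q$-subspaces of $\C$, and let $N$ be the number of $i\in\{3,5,\ldots,s\}$ such that $\zeta(i)U\not\subset W$. Let $B$ be a positive integer, with $B=1$ if $\dim U>1$, and put
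$$M=B\,(\dim U+\dim W)+N\dim U.$$
Then
$$M^{3/2}\geq\sqrt{\dim U}\ \frac{s}{1500\,\log s}\ \sum_{b=1}^B\frac1b.$$
\end{Th}

Several ingredients of the proof are borrowed. Working with many lattices $\frac1a\Z$ at once is the idea behind \cite{Zudilin,Sprang,FSZ,LY}. From \cite{SFSiegel} we take the use of high derivatives together with polynomials having only simple zeros, and the resulting denominators. That paper is also the source of the observation that it suffices to separate the rational part of the linear forms from the other parts (see also \cite{Li}). Determinants of size proportional to the main parameter are used in \cite{Fauzan,FLSZ}, and we estimate ours as in Laurent's method of interpolation determinants \cite{Laurent}. The multiplicity estimate is an instance of Fuchs' relation, as in \cite{BB,SFShid}.

Three features distinguish our construction from these works. First, each lattice carries its own differential operator. With $A$ lattices, the number of unknowns then grows like $A^2$ while the degrees of the polynomials grow only like $A$; this gives the exponent $3/2$. Second, the coefficients of the operators lie in $U$. For a number field $K$ of large degree we take $U$ strictly between $\Q$ and $K$, and non-vanishing is obtained by passing to an extremal subspace, in the manner of Petridis \cite{Petridis}. Third, the same operators serve along all arithmetic progressions of modulus $b\leq B$, which produces the harmonic sum.

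\bigskip

The linear forms are introduced in \S\ref{secconstr}, and their denominators are bounded in \S\ref{secarith}. In \S\ref{secasy} we estimate the determinants made out of them, and in \S\ref{secnonvan} we prove the rank statement that provides a non-zero determinant. Theorems~\ref{thmain}--\ref{thexp} are deduced in \S\ref{secelim}.

\section{Construction of the linear forms}\label{secconstr}

We keep the notation of Theorem~\ref{thexp}. Let $I$ be the set of $i\in\{3,5,\ldots,s\}$ with $\zeta(i)U\not\subset W$, and let $J=\{3,5,\ldots,s\}\setminus I$. Let $n$ be a large multiple of $B!$, and put
$$L=\frac{s+1}2,\qquad A=\Big\lceil\sqrt{M/\dim U}\,\Big\rceil,\qquad h=61An,\qquad\omega=2\pi\sqrt{-1}.$$
Asymptotic notation in $n$ refers to $n\to\infty$ with $s,U,W,B$ fixed. Unless stated otherwise, indices run over the ranges
$$1\leq a\leq A,\qquad1\leq b\leq B,\qquad0\leq c<b,\qquad0\leq k<n,\qquad0\leq t,\ell<L.$$
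When $b$, $c$ and $k$ occur in the same formula, $c$ is the remainder of $k$ modulo $b$. Note that $t+\ell\leq s-1$. We write $\partial=\d/\d x$.

\bigskip

Our basic function is the symmetrized digamma function
$$\Psi(x)=\sum_{m=1}^\infty\Big(\frac1{m-x}+\frac1{m+x}-\frac2m\Big)=\sum_{m=1}^\infty\frac{2x^2}{m(m^2-x^2)}.$$
Its poles are simple and lie at the non-zero integers. It satisfies
\begin{equation}\label{eqPsi}
\Psi(x)=2\sum_{\substack{i\geq3\\ i\ \mathrm{odd}}}\zeta(i)\,x^{i-1}\quad(|x|<1),\qquad\Psi(x)-\Psi(x-1)=\frac1{1-x}-\frac1x.
\end{equation}
Iterating the second identity, we find that
\begin{equation}\label{eqrho}
\rho_{a,b,k}(x):=\Psi\Big(\frac{a(x-c)}b\Big)-\Psi\Big(\frac{a(x-k)}b\Big)
=\frac ba\sum_{m=1}^{a(k-c)/b}\Big(\frac1{x_m-x}+\frac1{x_{m-1}-x}\Big),
\end{equation}
where $x_m=c+bm/a$. The points $x_m$ lie in $[0,n)$ and in the set
$$S_a=\tfrac1a\Z\cap[-5n,5n].$$

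For a $\Q$-subspace $U_1$ of $\C$, let $\calE(U_1)$ be the $\Q$-vector space of families $\bP=((P_{a,t}),(Q_{b,c}))$ of polynomials of degree less than $h$, with coefficients in $U_1$, such that each $P_{a,t}$ vanishes on $S_a$. To such a family we attach the differential operators and the functions
\begin{equation}\label{eqF}
\calL_a[g]=\sum_t\partial^t(P_{a,t}\,g),\qquad
F_{b,c}(x)=Q_{b,c}(x)+\sum_a\calL_a\Big[\Psi\Big(\frac{a(x-c)}b\Big)\Big].
\end{equation}
We also attach to it the numbers
\begin{align}
H_{b,k,\ell}&=\partial^\ell\Big(Q_{b,c}+\sum_a\calL_a[\rho_{a,b,k}]\Big)\Big|_{x=k},\label{eqH}\\
Y_{i,k,\ell}&=\partial^\ell\Big(\sum_a\calL_a\big[2a^{i-1}(x-k)^{i-1}\big]\Big)\Big|_{x=k}\qquad(i=3,5,\ldots,s),\label{eqY}\\
Z_{b,k,\ell}&=\sum_{i\in J}b^{1-i}\zeta(i)\,Y_{i,k,\ell}.\label{eqZ}
\end{align}
The first of these is well defined because each $P_{a,t}\,\rho_{a,b,k}$ is a polynomial.

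\begin{Lem}\label{lemforms}
Let $U_1\subset U$ and $\bP\in\calE(U_1)$. Then each $F_{b,c}$ is holomorphic on the disc $|x|\leq5n$, and
\begin{equation}\label{eqforms}
F_{b,c}^{(\ell)}(k)=H_{b,k,\ell}+Z_{b,k,\ell}+\sum_{i\in I}b^{1-i}\zeta(i)\,Y_{i,k,\ell},
\end{equation}
with $H_{b,k,\ell}\in U_1$, $Y_{i,k,\ell}\in U_1$ and $Z_{b,k,\ell}\in W$.
\end{Lem}

\begin{Proof}
The poles of $\Psi(a(x-c)/b)$ are simple and belong to $\frac1a\Z$, so those in the disc are cancelled by the zeros of $P_{a,t}$. Near $x=k$, Eqs.~\eqref{eqPsi} and \eqref{eqrho} give
$$\Psi\Big(\frac{a(x-c)}b\Big)=\rho_{a,b,k}(x)+\sum_{\substack{i\geq3\\ i\ \mathrm{odd}}}b^{1-i}\zeta(i)\cdot2a^{i-1}(x-k)^{i-1}.$$
At most $s-1$ derivatives are taken in \eqref{eqforms}, so the terms with $i>s$ contribute nothing. The last assertion follows from the definitions, since $\zeta(i)U\subset W$ for $i\in J$.
\end{Proof}

The numbers $Y_{i,k,\ell}$ do not depend on $b$. This is why $N$ is not multiplied by $B$ in the definition of $M$.

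\section{Arithmetic estimates}\label{secarith}

Let $\calB$ be the set of families with exactly one non-zero member, this member being
$$P_{a,t}(x)=\binom{ax+5an}j\ \text{ with }10an<j<h,\qquad\text{or}\qquad Q_{b,c}(x)=\binom xj\ \text{ with }0\leq j<h.$$
The polynomials of the first kind vanish on $S_a$, which has $10an+1$ elements, and there is one in each degree from $10an+1$ to $h-1$. Hence $\calB$ is a basis of $\calE(\Q)$. Write $d_m=\operatorname{lcm}(1,\ldots,m)$ and
$$\delta_n=\prod_{q=1}^sd_{\lfloor h/q\rfloor}.$$
By the prime number theorem,
\begin{equation}\label{eqdelta}
\log\delta_n\leq h\,(1+\log s)+o(n).
\end{equation}
Denominators of this size already appear in \cite{SFSiegel}.

\begin{Lem}\label{lemarith}
For every $\bP\in\calB$, all the numbers $\delta_nH_{b,k,\ell}$ and $\delta_nY_{i,k,\ell}$ are integers.
\end{Lem}

\begin{Proof}
Put $X=ax+5an$ for a family of the first kind, and $X=x$ for one of the second kind. In the first case, \eqref{eqrho} expresses $\rho_{a,b,k}$ as an integer combination of fractions $1/(X-q)$, where $q$ is an integer with $0\leq q<6an<j$. Each such denominator cancels one of the linear factors of $\binom Xj$, and each differentiation removes at most one more. Therefore, in both cases, the numbers \eqref{eqH} and \eqref{eqY} are integer combinations of numbers
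$$\eta=\frac1{j!}\prod_{q\in S}(X-q),$$
where $X\in\Z$ and $S$ is obtained from $\{0,\ldots,j-1\}$ by deleting at most $s$ elements.

Among $j$ consecutive integers, at least $\lfloor j/p^m\rfloor$ are divisible by a given prime power $p^m$, and at most $s$ of them have been deleted. Since $v_p(j!)=\sum_{m\geq1}\lfloor j/p^m\rfloor$, we get
$$v_p(\eta)\geq-\sum_{m\geq1}\min\big(s,\lfloor h/p^m\rfloor\big).$$
The sum on the right counts the pairs $(q,m)$ with $1\leq q\leq s$ and $p^m\leq h/q$, so it equals $v_p(\delta_n)$.
\end{Proof}

\section{Asymptotic estimates of the determinants}\label{secasy}

\begin{Lem}\label{lemsize}
Uniformly for $\bP\in\calB$, the numbers $|H_{b,k,\ell}|$, $|Y_{i,k,\ell}|$ and $\max_{|x|\leq4n}|F_{b,c}(x)|$ are at most $n^{O(1)}4^h$.
\end{Lem}

\begin{Proof}
If $R$ is a positive integer and $|X|\leq R$, then $|\binom Xj|\leq\binom{R+j}j\leq2^{R+j}$. As $10An\leq h$, the non-zero member of $\bP$ is bounded by $4^h$ on the disc $|x|\leq5n$.

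The circle $|x|=5n-\frac1{2a}$ is at distance at least $\frac1{2a}$ from $\frac1a\Z$. On this circle $a(x-c)/b$ is $O(n)$ and is at distance at least $\frac1{2b}$ from $\Z$, so the series defining $\Psi$ gives $\Psi(a(x-c)/b)=O(n^3)$. The functions $\rho_{a,b,k}$ and $(x-k)^{i-1}$ are also bounded there by $n^{O(1)}$. The product of $P_{a,t}$ with any of these three functions is holomorphic inside the circle, and Cauchy's inequalities give the result.
\end{Proof}

The linear forms \eqref{eqforms} are not small individually. The gain comes from the fact that they are values and derivatives of a bounded number of holomorphic functions.

\begin{Lem}\label{lemasy}
Consider a square matrix of size $\varrho=O(n)$, whose entries have modulus at most $n^{O(1)}4^h$. Suppose that each column comes with functions $F_{b,c}$, holomorphic and bounded by $n^{O(1)}4^h$ on $|x|\leq4n$, and that $BLn$ of the rows are given by the numbers $F_{b,c}^{(\ell)}(k)$. Then the determinant $\Delta$ of the matrix satisfies
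$$\log|\Delta|\leq\varrho h\log4-\frac{\log3}2\,L^2n^2\sum_{b=1}^B\frac1b+o(n^2).$$
\end{Lem}

\begin{Proof}
Fix $b$ and $c$, and put $m=Ln/b$. List the integers $k\equiv c\pmod b$ of $[0,n)$, each repeated $L$ times, as $y_0\leq\ldots\leq y_{m-1}$. The divided differences of $F=F_{b,c}$ satisfy
$$F[y_0,\ldots,y_j]=\frac1\omega\oint_{|x|=4n}\frac{F(x)\,\d x}{(x-y_0)\cdots(x-y_j)},\qquad
\big|F[y_0,\ldots,y_j]\big|\leq n^{O(1)}4^h(3n)^{-j}.$$
By Newton's interpolation formula, the $m$ numbers $F^{(\ell)}(k)$, ordered lexicographically in $(k,\ell)$, are obtained from the $m$ divided differences through a triangular matrix independent of $F$. If $(k,\ell)$ is in position $j$, where $0\leq j<m$, the diagonal entry is
$$\ell!\prod_{\substack{0\leq k'<k\\ k'\equiv c\ (\mathrm{mod}\ b)}}(k-k')^L\leq L!\,n^j.$$
We replace these $m$ rows with the divided differences, for every pair $(b,c)$, and expand the resulting determinant. Each pair contributes a factor $3^{-m(m-1)/2}$, and there are $b$ values of $c$ for each $b$. Thus
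$$|\Delta|\leq\varrho!\,\big(n^{O(1)}4^h\big)^\varrho\prod_{b=1}^B3^{-\frac12Ln(Ln/b-1)},$$
which implies the lemma.
\end{Proof}

\section{A non-vanishing result}\label{secnonvan}

The aim of this section is to show that the terms $H_{b,k,\ell}$ in \eqref{eqforms} remain independent after all the other terms have been set to zero.

\begin{Lem}\label{lemrank}
There is a non-zero $\Q$-subspace $U_1\subset U$, independent of $n$, with the following property for all large $n$. The map $\bP\mapsto(H_{b,k,\ell})_{b,k,\ell}$ sends
$$\big\{\bP\in\calE(U_1):\ Z_{b,k,\ell}=0\ \text{and}\ Y_{i,k,\ell}=0\ \text{for all }b,k,\ell\text{ and all }i\in I\big\}$$
onto $U_1^{BLn}$.
\end{Lem}

We first record the form of Fuchs' relation that we need. Put $\Sigma=\frac{\omega}{B!}\Z$.

\begin{Lem}\label{lemFuchs}
Let $\calX$ be a complex vector space of dimension $\mu\geq1$, consisting of holomorphic functions on the half-plane $\Re z>0$, and let $\tau>0$. Assume that:
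\begin{itemize}
\item[$(i)$] the elements of $\calX$ continue analytically along all paths in $\C\setminus\Sigma$, and $\calX$ is stable under continuation along loops and under the translation $z\mapsto z+\omega$;
\item[$(ii)$] near any $z_0\in\Sigma$, every branch of an element of $\calX$ has the form $g_1(z)+g_2(z)\log(z-z_0)$ with $g_1,g_2$ holomorphic at $z_0$;
\item[$(iii)$] every branch is $O(e^{\tau|\Re z|})$ on each of the half-strips $\pm\Re z\geq1$, $|\Im z|\leq10$.
\end{itemize}
If $\calX$ contains $r$ linearly independent functions that are holomorphic at $0$ and vanish there to order at least $h$, then
$$rh\leq2\tau\mu+B!\,\mu^2.$$
\end{Lem}

\begin{Proof}
Complete the $r$ functions to a basis of $\calX$, and let $\calW\neq0$ be its Wronskian. Continuation along a loop multiplies $\calW$ by a constant. Near $z_0\in\Sigma$, the function $\calW$ is a polynomial in $\log(z-z_0)$ with meromorphic coefficients. Comparing leading coefficients shows that the constant attached to a loop around $z_0$ is $1$, and the polynomial must then have degree $0$. Hence $\calW$ is meromorphic on $\C$, with poles only in $\Sigma$. Expanding the determinant and using $(ii)$, we see that its order is at least $-\mu^2$ at each point of $\Sigma$, and at least $rh-\mu^2$ at $0$.

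Translation by $\omega$ also multiplies $\calW$ by a non-zero constant. Therefore $\calW(z)=e^{\gamma z}V(e^z)$ for some $\gamma\in\C$, where $V$ is meromorphic on $\C\setminus\{0\}$ with poles only at roots of unity of order dividing $B!$. By $(iii)$ and Cauchy's inequalities, $V$ is a rational function with
$$\ord_0V\geq-\tau\mu-\Re\gamma,\qquad\ord_\infty V\geq-\tau\mu+\Re\gamma.$$
The orders of $V$ on the Riemann sphere add up to $0$, whence $rh-B!\,\mu^2-2\tau\mu\leq0$.
\end{Proof}

\begin{Proof}[Proof of Lemma~\ref{lemrank}]
In this proof $U$ and $W$ are regarded as abstract $\Q$-vector spaces, equipped with the linear maps $\zeta(i)\colon U\to W$ for $i\in J$. Tensor products are taken over $\Q$, and a subscript $<m$ indicates polynomials of degree less than $m$.

\medskip
\noindent\emph{Step 1: the choice of $U_1$.}
Let $\calT$ be the $\Q$-vector space of tuples $\Phi=(\Phi_1,\ldots,\Phi_A)$ with $\Phi_a\in U[X]_{<L}$ and $\Phi_a(0)=0$. For $\Phi\in\calT$ put
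$$\gamma_i(y)=\sum_a\Phi_a\Big(\frac{\d}{\d y}\Big)\big[2a^{i-1}y^{i-1}\big],\qquad
\gamma_\Phi=\bigg(\Big(\sum_{i\in J}b^{1-i}\zeta(i)\gamma_i\Big)_b,\ (\gamma_i)_{i\in I}\bigg)\bmod y^L.$$
Consider the complex vector space
$$\calY=\Big((W^B\oplus U^I)\otimes\C[y]/(y^L)\Big)\oplus\bigoplus_a\ \bigoplus_{\alpha\in\frac1a\Z/\Z}U\otimes\C[X]_{<L}$$
and its automorphism
$$\sigma\big(\gamma,(\phi_{a,\alpha})\big)=\Big(e^{\omega y}\gamma,\ \big(e^{\omega\alpha}\phi_{a,\alpha}(X-\omega)\big)\Big).$$
Define $\iota\colon\calT\to\calY$ by taking $\gamma=\gamma_\Phi$ and $\phi_{a,\alpha}=\Phi_a$ for every $\alpha$.

For a $\Q$-subspace $\calC\subset\calT$, let $\langle\calC\rangle$ be the smallest $\sigma$-stable complex subspace of $\calY$ containing $\iota(\calC)$. Let $U(\calC)\subset U$ be the span of all coefficients of the polynomials occurring in the elements of $\calC$. Put
$$\nu(\calC)=\dim_\C\langle\calC\rangle+L\Big(B+\frac{A(A+1)}2\Big)\dim U(\calC).$$
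Since $M\leq A^2\dim U$ and $L\geq2$, we have
$$\nu(\calT)\leq L\big(M+A(A+1)\dim U\big)\leq3A^2L\dim U,\qquad\dim\calT=A(L-1)\dim U\geq\tfrac12AL\dim U.$$
The ratio $\nu(\calC)/\dim\calC$ takes finitely many values as $\calC$ runs over the non-zero subspaces of $\calT$. Fix a subspace $\calC$ at which it is minimal. The minimum is at most $6A$, so that
\begin{equation}\label{eqextremal}
\nu(\calC)-\nu(\calC')\leq6A\,\dim(\calC/\calC')\qquad\text{for every $\Q$-subspace }\calC'\subset\calC.
\end{equation}
We take $U_1=U(\calC)$. Nothing in this step depends on $n$.

\medskip
\noindent\emph{Step 2: a linear relation.}
Let
$$\calF=\big(\Q[x]_{<h}\otimes\calC\big)\oplus\bigoplus_{b,c}U_1[x]_{<h}.$$
The components in the second summand play the role of the $Q_{b,c}$. An element $R\otimes\Phi$ of the first summand defines the operators $\calL_a[g]=R\cdot\Phi_a(\partial)g$. These have the shape \eqref{eqF}, with polynomials $P_{a,t}\in U_1[x]_{<h}$ given by
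\begin{equation}\label{eqright}
\sum_tP_{a,t}(x)X^t=\sum_{j\geq0}\frac{(-1)^j}{j!}R^{(j)}(x)\,\Phi_a^{(j)}(X).
\end{equation}
We extend this by linearity. An element of $\calF$ gives a family in $\calE(U_1)$ as soon as each $P_{a,t}$ vanishes on $S_a$. Formulas \eqref{eqY} and \eqref{eqZ} make sense on all of $\calF$. So does \eqref{eqH}, once we subtract from $\calL_a[\rho_{a,b,k}]$ its principal parts, which changes nothing when each $P_{a,t}$ vanishes on $S_a$. For the element $R\otimes\Phi$, the numbers $Z_{b,k,\ell}$ and $Y_{i,k,\ell}$ with $i\in I$ are the components of the $\ell$th derivative of $R(k+y)\gamma_\Phi(y)$ at $y=0$.

Suppose that the map in the lemma is not onto. Then there are $\Q$-linear forms $\lambda_{b,k,\ell}\colon U_1\to\Q$, not all zero, with the following property. The form
$$\Lambda=\sum_{b,k,\ell}\lambda_{b,k,\ell}(H_{b,k,\ell})$$
vanishes on the common kernel in $\calF$ of the $Z_{b,k,\ell}$, of the $Y_{i,k,\ell}$ with $i\in I$, and of the values $P_{a,t}(\alpha)$ with $\alpha\in S_a$. Consequently $\Lambda$ factors through these maps. This means that $\Lambda$ vanishes on the second summand of $\calF$, and that there are $\Q$-linear forms $\chi_k$ and $\chi_{a,\alpha}$, with rational values, such that
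\begin{equation}\label{eqrelation}
\Lambda(R\otimes\Phi)+\sum_k\chi_k\big(R(k+y)\gamma_\Phi\big)+\sum_a\sum_{\alpha\in S_a}\chi_{a,\alpha}\Big(\sum_tP_{a,t}(\alpha)X^t\Big)=0
\end{equation}
for all $R\in\Q[x]_{<h}$ and $\Phi\in\calC$.

For $\xi\in U_1$ define polynomials with rational coefficients by
$$p_{b,k}^\xi(v)=\sum_\ell\lambda_{b,k,\ell}(\xi)\,v^\ell,\qquad f_b^\xi(u,v)=\sum_kp_{b,k}^\xi(v)\,u^k.$$
The subspace $U'=\{\xi\in U_1:f_b^\xi=0\text{ for all }b\}$ is different from $U_1$, because the $\lambda_{b,k,\ell}$ are not all zero. The vanishing of $\Lambda$ on the elements $Q_{b,c}=\xi x^j$ with $j<h$ says that
\begin{equation}\label{eqpoly}
\sum_{k\equiv c\ (\mathrm{mod}\ b)}p_{b,k}^\xi(v)\,e^{kv}=O(v^h)\qquad\text{as }v\to0.
\end{equation}

\medskip
\noindent\emph{Step 3: generating series.}
The left-hand side of \eqref{eqrelation} is defined for polynomials $R$ of any degree. We evaluate it at $R=x^j$, multiply by $z^j/j!$ and sum over $j\geq0$. This amounts to taking $R=e^{xz}$, and the result is $O(z^h)$ as $z\to0$.

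For $R=e^{xz}$, the right-hand side of \eqref{eqright} equals $e^{xz}\Phi_a(X-z)$. Hence the last two terms of \eqref{eqrelation} contribute $E(\iota\Phi)(z)$. Here the forms $\chi$ are extended $\C$-linearly, and $E$ is the linear map from $\calY$ to entire functions defined by
$$E\big(\gamma,(\phi_{a,\alpha})\big)(z)=\sum_k\chi_k\big(e^{(k+y)z}\gamma\big)+\sum_a\sum_{\alpha\in S_a}e^{\alpha z}\chi_{a,\alpha}\big(\phi_{a,\alpha\bmod1}(X-z)\big).$$
By the definition of $\sigma$,
\begin{equation}\label{eqequiv}
E(\eta)(z+\omega)=E(\sigma\eta)(z)\qquad\text{for all }\eta\in\calY.
\end{equation}

To compute the first term of \eqref{eqrelation}, we start from
$$\frac{e^{xz}-e^{\alpha z}}{\alpha-x}=-\int_0^ze^{\alpha w}e^{x(z-w)}\,\d w.$$
Applying $(-\d/\d\alpha)^t$ shows that $e^{xz}\,\partial^t\frac1{\alpha-x}$, with its principal part at $x=\alpha$ removed, is equal to $-\int_0^z(-w)^te^{\alpha w}e^{x(z-w)}\,\d w$. Moreover, with $x_m$ as in \eqref{eqrho},
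$$\frac ba\sum_{m=1}^{a(k-c)/b}\big(e^{x_mw}+e^{x_{m-1}w}\big)=(e^{kw}-e^{cw})\,\kappa_{b/a}(w),\qquad\text{where }\kappa_\beta(w)=\beta\coth\frac{\beta w}2.$$
Writing $\Phi_a=\sum_{t\geq1}\xi_{a,t}X^t$, we conclude that the first term of \eqref{eqrelation} contributes
$$-\sum_{a,b,k}\ \sum_{t\geq1}\int_0^z(-w)^t\kappa_{b/a}(w)\,(e^{kw}-e^{cw})\,p_{b,k}^{\xi_{a,t}}(z-w)\,e^{k(z-w)}\,\d w.$$
The functions $w^t\kappa_{b/a}(w)$ are holomorphic at $0$, because $t\geq1$. By \eqref{eqpoly}, the part involving $e^{cw}$ is therefore $O(z^h)$. The remaining part is
\begin{equation}\label{eqD}
D_\Phi(z)=-\sum_{a,b}\ \sum_{t\geq1}\int_0^z(-w)^t\kappa_{b/a}(w)\,f_b^{\xi_{a,t}}(e^z,z-w)\,\d w.
\end{equation}
All the series involved have rational coefficients, so we have obtained a $\Q$-linear map
$$G\colon\calC\to z^h\Q[[z]],\qquad G(\Phi)=D_\Phi+E(\iota\Phi).$$

\medskip
\noindent\emph{Step 4: the kernel $\calC'$ of $G$.}
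We claim that
\begin{equation}\label{eqkernel}
U(\calC')\subset U'\qquad\text{and}\qquad E(\langle\calC'\rangle)=\{0\}.
\end{equation}
Let $\Phi\in\calC'$, so that $D_\Phi=-E(\iota\Phi)$ is entire. For a positive rational number $\beta$, put
$$g_{\beta,t}=\sum_{(a,b):\ b/a=\beta}f_b^{\xi_{a,t}}.$$
Suppose that these polynomials are not all zero, and let $\beta$ be maximal such that some $g_{\beta,t}$ is non-zero. For a prime $p>AB$, the point $w_0=\omega p/\beta$ is a simple pole of $\kappa_\beta$, with residue $2$. It is not a pole of $\kappa_{b/a}$ when $b/a<\beta$, since $b/(a\beta)$ is then a non-integral rational number with denominator at most $AB$. Continuation of \eqref{eqD} around $w_0$ thus adds to $D_\Phi$ the function
$$-2\omega\sum_{t\geq1}(-w_0)^tg_{\beta,t}(e^z,z-w_0),$$
which must vanish. As $z$ and $e^z$ are algebraically independent, $\sum_t(-w_0)^tg_{\beta,t}=0$. This holds for infinitely many $w_0$, a contradiction. Hence all $g_{\beta,t}$ are zero. It follows that $D_\Phi=0$ and $E(\iota\Phi)=0$. The kernel of $E$ is $\sigma$-stable by \eqref{eqequiv}, and the second part of \eqref{eqkernel} follows.

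If $B=1$, then $f_1^{\xi_{a,t}}=g_{1/a,t}=0$, so that all $\xi_{a,t}$ lie in $U'$. If $B>1$, then $\dim U=1$, and we write $U_1=U=\Q\xi$. Let $b$ be maximal with $f_b^\xi\neq0$. If $\xi_{a,t}\neq0$ for some $a$ and $t$, take $a$ minimal for this $t$. Then exactly one term of $g_{b/a,t}$ is non-zero, which is impossible. So $\Phi=0$ in this case, and \eqref{eqkernel} is proved.

Put $r=\dim(\calC/\calC')$. We have $r\geq1$, since $U(\calC')\subset U'\neq U_1$. The image of $G$ contains $r$ elements of $z^h\Q[[z]]$ that are linearly independent over $\Q$, and hence over $\C$.

\medskip
\noindent\emph{Step 5: counting zeros.}
On the half-plane $\Re z>0$, let $\calX$ be the complex span of $E(\langle\calC\rangle)$ and of the functions
\begin{align}
&\frac{\partial^\ell f_b^\xi}{\partial v^\ell}(e^z,z)&&(1\leq b\leq B,\ 0\leq\ell<L),\label{eqgenone}\\
&\sum_b\int_1^zw^t\kappa_{b/a}(w+m\omega)\,f_b^\xi(e^z,z-w)\,\d w&&(0\leq m<a\leq A,\ 0\leq t<L),\label{eqgentwo}
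\end{align}
where $\xi$ runs over $U_1$. These functions depend linearly on the class of $\xi$ modulo $U'$. By \eqref{eqkernel} and \eqref{eqextremal}, the dimension $\mu$ of $\calX$ satisfies
\begin{equation}\label{eqmu}
\mu\leq\dim\langle\calC\rangle-\dim\langle\calC'\rangle+L\Big(B+\frac{A(A+1)}2\Big)\dim(U_1/U')\leq\nu(\calC)-\nu(\calC')\leq6Ar.
\end{equation}

We check the hypotheses of Lemma~\ref{lemFuchs}. Taylor's formula gives
$$f_b^\xi(e^z,z-w)=\sum_\ell\frac{(-w)^\ell}{\ell!}\,\frac{\partial^\ell f_b^\xi}{\partial v^\ell}(e^z,z).$$
Thus \eqref{eqgentwo} is a sum of functions \eqref{eqgenone}, each multiplied by a primitive of a meromorphic function whose poles are simple and lie in $\Sigma$. This gives the analytic continuation and $(ii)$. It also shows that changing the path or the base point in \eqref{eqgentwo} adds a linear combination of the functions \eqref{eqgenone}. So $\calX$ is stable under continuation along loops, and it contains $D_\Phi$, hence $G(\Phi)$, for every $\Phi\in\calC$.

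The space $E(\langle\calC\rangle)$ is stable under $z\mapsto z+\omega$ by \eqref{eqequiv}, and so is the span of \eqref{eqgenone} by Taylor's formula. In \eqref{eqgentwo}, this translation followed by the substitution $w\mapsto w+\omega$ changes the base point, and replaces $w^t$ with $(w+\omega)^t$ and $m$ with $m+1$. Since $a\omega$ is a period of each $\kappa_{b/a}$, the result lies in $\calX$. This completes the proof of $(i)$.

Finally, the functions $\kappa_{b/a}$ are bounded on $|\Re w|\geq1$, so the primitives above have polynomial growth on the half-strips. All exponentials $e^{\alpha z}$ that occur have $|\alpha|\leq5n$. Hence $(iii)$ holds with $\tau=5n+1$.

Lemma~\ref{lemFuchs} now gives $rh\leq2(5n+1)\mu+B!\,\mu^2$. We divide by $r$ and use \eqref{eqmu}, together with $\mu\leq\nu(\calC)$, to get
$$61An\leq12A(5n+1)+B!\,\nu(\calC)^2.$$
This is false for large $n$, and Lemma~\ref{lemrank} follows.
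\end{Proof}

\section{Elimination of the zeta values}\label{secelim}

\begin{Proof}[Proof of Theorem~\ref{thexp}]
Let $U_1$ be given by Lemma~\ref{lemrank}. Fix a basis $\xi_1,\xi_2,\ldots$ of $U_1$ and a basis of $W$. Consider the rational matrix whose columns are indexed by the basis $\{\xi_j\bP:\bP\in\calB\}$ of $\calE(U_1)$, and whose rows are of two kinds:
\begin{itemize}
\item the coordinates of the $H_{b,k,\ell}\in U_1$;
\item the coordinates of the $Z_{b,k,\ell}\in W$, and those of the $Y_{i,k,\ell}\in U_1$ with $i\in I$.
\end{itemize}
There are at most $MLn$ rows. By Lemma~\ref{lemrank}, for large $n$ the rows of the first kind are linearly independent modulo the span of the rows of the second kind. We keep all rows of the first kind and a maximal independent set of rows of the second kind. Choosing suitable columns, we obtain a non-zero minor $\Delta_n$ of size $\varrho\leq MLn$.

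By Lemma~\ref{lemarith}, there is a positive integer $C$, independent of $n$, such that $C\delta_n$ is a common denominator of the entries. With \eqref{eqdelta} this yields
\begin{equation}\label{eqlower}
\log|\Delta_n|\geq-\varrho h\,(1+\log s)+o(n^2).
\end{equation}

For each $(b,k,\ell)$, replace the row given by the $\xi_1$-coordinate of $H_{b,k,\ell}$ with the row of the numbers $F_{b,c}^{(\ell)}(k)$. By \eqref{eqforms}, the new row is $\xi_1$ times the old one plus a complex linear combination of rows that are not replaced. Here we use that every discarded row of the second kind is a combination of those we kept. The new determinant is therefore $\xi_1^{BLn}\Delta_n$. Lemmas~\ref{lemsize} and~\ref{lemasy} apply to it, and give
\begin{equation}\label{equpper}
\log|\Delta_n|\leq\varrho h\log4-\frac{\log3}2\,L^2n^2\sum_{b=1}^B\frac1b+o(n^2).
\end{equation}
We compare \eqref{eqlower} with \eqref{equpper}, use $\varrho h\leq61AMLn^2$, and let $n\to\infty$. This gives
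$$61\,AM\log(4es)\geq\frac{\log3}2\,L\sum_{b=1}^B\frac1b.$$
Now $A\leq2\sqrt{M/\dim U}$ and $L\geq s/2$, while $\log(4es)\leq3.2\log s$ for $s\geq3$. Since $61\cdot2\cdot3.2\cdot4/\log3<1500$, the theorem follows.
\end{Proof}

In the next two proofs we put $V=\Span_\Q(\zeta(3),\zeta(5),\ldots,\zeta(s))$, and the product of two $\Q$-subspaces of $\C$ means the span of the products of their elements. As $(17000/1500)^2>125$, the case $N=0$, $B=1$ of Theorem~\ref{thexp} shows that
\begin{equation}\label{eqexp}
(\dim U+\dim W)^3\geq125\,T^2\dim U\qquad\text{whenever }UV\subset W.
\end{equation}

\begin{Proof}[Proof of Theorem~\ref{ththeta}]
Write $\Theta_u=\Span_\Q(1,\theta,\ldots,\theta^{u-1})$. If $\theta$ is algebraic of degree less than $d$, we replace $d$ with this degree. This does not change $\Theta_d$ and does not decrease the bound, so we may assume that $\dim\Theta_d=d$.

Let $m=\dim\big((V+\Theta_d)/\Theta_d\big)$, and let $V'$ be spanned by $m$ of the zeta values whose classes form a basis of this quotient. For $1\leq u\leq d$ we apply \eqref{eqexp} to $U=\Theta_u$ and $W=\Theta_{2d}+UV'$, and obtain
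$$(3d+um)^3\geq125\,T^2u.$$
If $m=0$, the choice $u=d$ gives $27d^2\geq125\,T^2$, contrary to $d\leq T$. If $1\leq m\leq d$, we take $u=\lceil d/m\rceil$. Then $um\leq2d$, so that $d^3\geq T^2d/m$, that is, $m\geq(T/d)^2$. If $m>d$, the choice $u=1$ gives $64m^3\geq125\,T^2$, so that $m\geq T^{2/3}$.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{thprod}]
Put $V^0=\Q$ and $V^j=V^{j-1}V$. Multiplication by $\zeta(3)$ embeds $V^{j-1}$ into $V^j$. Hence \eqref{eqexp}, with $U=V^{j-1}$ and $W=V^j$, implies
$$\dim V^j\geq T^{2/3}\,(\dim V^{j-1})^{1/3}.$$
By induction on $j$ we get $\dim V^j\geq T^{1-3^{-j}}$.
\end{Proof}

\begin{Proof}[Proof of Theorem~\ref{thmain}]
The first assertion follows from Theorem~\ref{ththeta}, applied to a primitive element $\theta$ of $K$. For the second, apply Theorem~\ref{thexp} with $U=\Q$, $W=K$ and $B=\lfloor s^{\eps/2}\rfloor$. Then $N$ is the number of values outside $K$, and $\sum_{b\leq B}1/b\geq\log(B+1)\geq\frac\eps2\log s$. Therefore
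$$N\geq\Big(\frac{\eps s}{3000}\Big)^{2/3}-B(d+1)\geq\frac{(\eps s)^{2/3}}{209}-2s^{2/3-\eps/2},$$
which is at least $\frac1{210}(\eps s)^{2/3}$ once $s\geq s_0(\eps)$.
\end{Proof}

\end{document}
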